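\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\HH}{\mathbb H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cP}{\mathcal P}
\newcommand{\sH}{\mathsf H}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\pr}{pr}

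\title{Picard numbers in abelian \'etale covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setcounter{tocdepth}{1}

\begin{abstract}
Let $X$ be a smooth projective complex variety. The N\'eron--Severi groups of the abelian \'etale covers of $X$ decompose according to the torsion characters of $\pi_1(X)$. We prove that the characters occurring with multiplicity at least $m$ are the torsion points of a finite union of torsion cosets. This is the analogue for divisor classes of the theorem of Green--Lazarsfeld and Simpson. It implies that the Picard numbers of the congruence covers of $X$ are polynomial periodic.

The proof combines the equidistribution of torsion points at one prime $p$ with a statement, uniform in the character, on the action of inertia on cohomology modulo $p$. The $p$-primary part of a character is controlled by the Kummer extension attached to the Albanese map.
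\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth connected projective variety over $\C$, of dimension at least $2$. For $n\geq1$, let $X_n\to X$ be the \'etale cover with group $H_1(X,\Z/n)$. We identify a character $\chi$ of finite order of $\pi_1(X)$ with a torsion point of $\Pic(X)$, and we write $\C_\chi$ for its local system. The cohomology of $X_n$ is the sum of the $H^*(X,\C_\chi)$ with $\chi^n=1$.

By Green--Lazarsfeld \cite{GL} and Simpson \cite{Sim}, the dimensions of these spaces, and of their Hodge components, jump along finitely many \emph{torsion cosets}, that is, translates of abelian subvarieties by torsion points. Consequently the Betti and Hodge numbers of $X_n$ are \emph{polynomial periodic}: they are polynomials in $n$ with periodic coefficients. See Sarnak--Adams \cite{SA}, Hironaka \cite{Hir} and Budur \cite{Bud}.

Here we settle the same problem for the Picard number. The multiplicity of $\chi$ in the N\'eron--Severi group only makes sense when $\chi$ is torsion, and it has no evident semicontinuity. When $X$ is an elliptic surface, the problem contains the question of Silverman \cite{Sil} and Ellenberg \cite{Ell} on Mordell--Weil ranks in unramified abelian towers of curves. That question was answered very recently by Dolce and Tropeano \cite{DT}. Their theorem deals with the covers of $X$ pulled back from a curve. We treat all abelian \'etale covers of every $X$.

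\subsection{Main statements}
Let $X'\to X$ be a finite abelian \'etale cover on which $\chi$ is trivial. Then $H^2(X,\C_\chi)$ is an eigenspace of $H^2(X',\C)$.

\begin{definition}
We put
\[
\NS(\chi):=H^2(X,\C_\chi)\cap(\NS(X')\otimes\C),\qquad \rho(\chi):=\dim\NS(\chi),
\]
and $\Sigma_m(X):=\{\chi\mid\rho(\chi)\geq m\}$.

Let $a:X\to A$ be a morphism to an abelian variety. A prime divisor of $X'$ is \emph{contracted} if its image in $A$ is a point. We say that $\chi$ is \emph{exceptional} for $a$ if $\NS(\chi)$ is not contained in the span of the contracted divisors.
\end{definition}

None of this depends on $X'$. Our main result is the following.

\begin{theorem}\label{thm:main}
For every $m\geq1$, the set $\Sigma_m(X)$ is the set of torsion points of a finite union of torsion cosets in $\Pic(X)$.
\end{theorem}

We deduce it from a generic vanishing theorem, which also identifies the divisors responsible for the cosets.

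\begin{theorem}\label{thm:generic}
Let $a:X\to A$ be a morphism to an abelian variety $A\neq0$ such that $a^*$ is injective on $1$-forms. Then the torsion points $\chi\in\Pic^0(A)$ for which $a^*\chi$ is exceptional are not Zariski dense.
\end{theorem}

\begin{corollary}\label{cor:periodic}
There are finitely many integers $c_i\in\Z$, $d_i\geq1$, $g_i\geq0$ such that
\[
\forall n\geq1,\qquad \rho(X_n)=\sum_{i\,:\,d_i\mid n}c_i\,n^{2g_i}.
\]
\end{corollary}

\begin{corollary}\label{cor:simple}
If $X\to A$ is a finite morphism to a simple abelian variety, then its pull-backs by the isogenies $A'\to A$ have bounded Picard number.
\end{corollary}

\begin{corollary}\label{cor:jac}
Let $C_1,C_2$ be smooth projective curves whose Jacobians have no common isogeny factor. Then the rank of $\Hom(J(C_1'),J(C_2'))$ is bounded as $C_1'\to C_1$ and $C_2'\to C_2$ range through the connected abelian \'etale covers.
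\end{corollary}

When one of the two covers is fixed, the last statement is contained in \cite{DT}. Our proofs are not effective.

\subsection{Comparison with a theorem of Dolce and Tropeano}
We use the following part of \cite[Theorem A(i)]{DT} to treat the case of Theorem~\ref{thm:generic} in which $a(X)$ is a curve.

\begin{theorem}[Dolce--Tropeano]\label{thm:DT}
Let $C$ be a smooth projective complex curve and $P$ an abelian variety over $\C(C)$. The rank of $P(\C(C'))$, modulo the complex points of its $\C(C')/\C$-trace, is bounded as $C'$ ranges through the connected abelian \'etale covers of $C$.
\end{theorem}

The idea of iterating the Deligne--Illusie splitting along the line bundles $L,L^p,L^{p^2},\dots$ appears in \cite{DT}, for curves. There the prime $p$ is chosen not to divide the order of $\chi$, so it grows with that order, and the conjugates of $\chi$ are counted.

In our situation there may be infinitely many exceptional characters, and counting conjugates does not show that they lie in a proper closed subset. We keep $p$ fixed instead, and allow an arbitrary power of $p$ to divide the order.

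\subsection{Strategy}
Theorem~\ref{thm:generic} reduces to the case of a surface over $\ol\Q$ which is generically finite over its image. The proof then has two ingredients.

\subsubsection{Frobenius chains}
Let $L$ be torsion of order prime to $p$. An inertia-stable subspace of the cohomology modulo $p$ of the associated cover gives a sequence of Hodge cohomology classes with coefficients in the $L^{p^j}$. We call it a \emph{chain}. In \S\ref{sec:negative} we show that chains degenerate when $L$ is replaced by a negative line bundle. The model is Raynaud's proof of Kodaira vanishing \cite{DI}, to which we add Hara's theorem on tight closure. In \S\ref{sec:generic} we show that a chain for a generic $L\in\Pic^0(A)$ is a combination of such negative chains.

\subsubsection{Galois representations}
Write $\chi=L\cdot\chi_p$, where $\chi_p$ has $p$-power order. The cover defined by $\chi$ may have bad reduction. However, a divisor class on it is congruent to a class $u$ on the cover defined by $L$. In \S\ref{sec:galois} we bound the orbit of $u$ under inertia, independently of $\chi$. For general $L$, the results on chains force $u$ to be unramified. The congruence to the next order, which involves the Kummer extension, then forces the subgroup of order $p$ of $\langle\chi\rangle$ to define an unramified class in $H^1(A,\F_p)$.

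\subsubsection{Conclusion}
In \S\ref{sec:proof} we start from a dense set of exceptional characters. We choose $p$ so that their prime-to-$p$ parts are still dense, and a place above $p$ at which the last conclusion is false. Equidistribution provides a Galois conjugate with general reduction, which is a contradiction.

\section{Frobenius chains with negative coefficients}\label{sec:neg}\label{sec:negative}

The main result of this section is Theorem~\ref{thm:negative}.

\subsection{Setting}\label{sec:setting}
The following notation is in force in \S\S\ref{sec:negative}--\ref{sec:galois}. Let $p\geq11$ be a prime, and let $k=\ol\F_p$, $W=W(k)$, $K=W[1/p]$ and $I=\Gal(\ol K/K)$.

Let $X_W$ be a smooth projective surface over $W$ with connected fibres. Let $a:X_W\to A_W$ be a morphism to an abelian scheme of relative dimension $q$, with dual $B_W$. We write $X,A,B$ for the special fibres, $\omega_A=H^0(A,\Omega^1_A)$, and $F$ for the absolute Frobenius. Points of $B$ are viewed as line bundles on $X$.

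Let $\Gamma$ be a finite group of order prime to $p$ acting on $X_W$ over $A_W$, and let $e\in\Z_{(p)}[\Gamma]$ be a central idempotent. We make five assumptions. They will be verified in \S\ref{sec:spread}.

\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} The map $X\to a(X)$ is generically finite. The curves $E_1,\dots,E_\nu$ it contracts are the special fibres of smooth curves in $X_W$ contracted by $a$, and the matrix $(E_i\cdot E_l)$ is invertible modulo $p$.
\item\label{H2} The map $a^*:\omega_A\to H^0(X,\Omega^1)$ is injective, and $B$ has a polarisation of degree prime to $p$.
\item\label{H3} There is a finite union $\Delta\subset B$ of proper algebraic subgroups containing
\[
\{L\in B\mid eH^l(X,\Omega^i\otimes L)\neq0\}
\]
whenever $i+l\neq2$. If $i+l<2$, this set has codimension at least $3-i-l$.
\item\label{H4} Let $f:X\to Y$ be the Stein factorisation of $a$. Then $R^1f_*\Omega^2=0$. Moreover $f_*\Omega^2$ is the parameter test module of $Y$: locally, it is the smallest non-zero submodule of $\omega_Y$ stable under the trace of Frobenius.
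\item\label{H5} We have $p>(2q+1)b$, where $b$ bounds the dimension of $H^2(X_{\ol K},-)$ on all rank one local systems with finite monodromy, over any coefficient field.
\end{enumerate}

\subsection{Fontaine--Laffaille theory}
Let $\mathsf{MF}$ be the category of finite-dimensional filtered $k$-vector spaces $M$, with jumps (\emph{weights}) in $[0,p-2]$, equipped with a $p$-linear bijection $\phi:\gr M\to M$. We identify the group of characters $I\to k^\times$ with $\Z_{(p)}/\Z$, the fundamental character of level $h$ corresponding to $1/(p^h-1)$. Let
\[
\mathcal C:=\Bigl\{\pm\sum_{i\geq1}c_ip^{-i}\Bigm| c_i\in\{0,1,2\}\Bigr\}\subset\mathbb R/\Z.
\]
This is a closed set of measure zero. We rely on the following two theorems.

\begin{theorem}[Fontaine--Laffaille \cite{FL}]\label{thm:FL}
The category $\mathsf{MF}$ is abelian and its morphisms are strict. There is an exact fully faithful functor $\mathbf T$ from $\mathsf{MF}$ to $\F_p[I]$-modules. It preserves dimensions, it preserves tensor products in the range of weights, and its image is stable under subquotients.

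The module $\mathbf T(M)$ is trivial if and only if all the weights of $M$ are zero. If they are at most $2$, the characters occurring in $\mathbf T(M)\otimes k$ belong to $\mathcal C$.
\end{theorem}

\begin{theorem}[Faltings {\cite[\S\S IV--V]{Fal89}}; see also \cite{DI,OV}]\label{thm:Faltings}
Let $\cV$ be an object of Faltings' category $\mathcal{MF}^\nabla_{[0,1]}(X_W)$ killed by $p$, and let $\mathbb V$ be the associated local system on $X_K$, normalised covariantly. The divided Frobenius maps give an isomorphism
\begin{equation}\label{eq:phi}
\phi:\bigoplus_i\gr^i\DR(\cV)\longrightarrow F_*\DR(\cV)
\end{equation}
in the derived category of $\cO_X$-modules. The Hodge spectral sequence degenerates, \eqref{eq:phi} makes $H^l_{dR}(X,\cV)$ an object of $\mathsf{MF}$, and
\[
\mathbf T(H^l_{dR}(X,\cV))=H^l(X_{\ol K},\mathbb V).
\]
The same holds on smooth projective curves, and these constructions are compatible with pull-backs and cup products.
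\end{theorem}

We use two such objects. The first is $\cV=\cO$, with $\mathbb V=\F_p$. In this case \eqref{eq:phi} induces the inverse Cartier isomorphism on cohomology sheaves.

The second is the \emph{Kummer extension}. Let $V:=H^1(A_{\ol K},\F_p)$. Let $\mathbb K$ be the local system whose fibre at $x$ is the space of $\F_p$-valued affine functions on the $A[p]$-torsor $[p]^{-1}(a(x))$. It is dual to the $p$-torsion of the $1$-motive $[\Z\to A]$ defined by $a$. By \cite[\S VII]{Fal89} and \cite{ABV}, it is associated with the de Rham realisation $\cK$ of this $1$-motive modulo $p$, whose fibres are the $H^1_{dR}(A,\{0,a(x)\})$. We have corresponding exact sequences
\[
0\to\F_p\to\mathbb K\to V\to0,\qquad 0\to\cO\to\cK\to H^1_{dR}(A)\otimes\cO\to0.
\]
Here $\Fil^1\cK=\omega_A\otimes\cO$, and
\begin{equation}\label{eq:higgs}
\gr^1\DR(\cK)=\bigl[\omega_A\otimes\cO\to\gr^0\cK\otimes\Omega^1\bigr],
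\end{equation}
in degrees $0$ and $1$. Up to sign, the differential is $a^*$ followed by the inclusion of $\Omega^1$.

In both cases $\cV$ is pulled back from $A$, and each $\gr^i\DR(\cV)$ is a successive extension of the complexes $\Omega^l[-l]$.

\subsection{Chains}
Let $\kappa\supset k$ be a perfect field, $A'\to A_\kappa$ a finite \'etale morphism, and $X'=X_\kappa\times_{A_\kappa}A'$. For a line bundle $N$ pulled back from $A'$, we put
\[
G^i(N):=e\HH^2(X',\gr^i\DR(\cV)\otimes N),\qquad
D^i(N):=e\HH^2(X',\Fil^i\DR(\cV)\otimes N^p),
\]
where $N^p=F^*N$ has its canonical connection. The projection formula and \eqref{eq:phi} give $p$-linear maps $\phi:G^i(N)\to D^0(N)$. There are also natural maps $D^i(N)\to D^0(N)$ and $D^i(N)\to G^i(N^p)$. For $\cV=\cK$, the complex \eqref{eq:higgs} gives a map
\[
\pr:G^1(N)\to H^2(X',N)\otimes_k\omega_A.
\]

\begin{definition}
A \emph{type} consists of integers $w_1,\dots,w_d\geq0$ and a matrix $(g_{rs})\in\mathrm{GL}_d(\kappa)$. A \emph{$\cV$-chain for $N$} of this type is a family
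\[
x_{r,j}\in G^{w_r}(N^{p^j}),\qquad 1\leq r\leq d,\quad j\geq0,
\]
with the following property. For all $r,j$ there is $y_{r,j}\in D^{w_r}(N^{p^j})$ whose image in $D^0(N^{p^j})$ is $\sum_sg_{rs}\phi(x_{s,j})$, and whose image in $G^{w_r}(N^{p^{j+1}})$ is $x_{r,j+1}$. We call $w_r$ the \emph{weight} of the terms $x_{r,j}$.
\end{definition}

For the rest of this section, $\kappa$ is algebraically closed and $\cN$ is the pull-back of an ample line bundle on $A'$. We put $N_j:=\cN^{-p^j}$. Let $E\subset X'$ be the union of the contracted curves. We fix a trivialisation of $\cN$ near $E$ which comes from $A'$. Each contracted curve has a cycle class in $H^1_E(X',\Omega^1)$, and thus a class in each $H^1(X',\Omega^1\otimes N_j)$.

\begin{theorem}\label{thm:negative}\leavevmode
\begin{enumerate}
\item In an $\cO$-chain for $\cN^{-1}$ and for $j\gg0$, the terms of weight $2$ vanish, and the terms of weight $1$ are linear combinations of classes of contracted curves.
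\item Let $u\in H^2(X',\cN^{-1})$ and $0\neq\omega\in\omega_A\otimes\kappa$. Assume that $F^j(u)\otimes\omega$ is in the image of $\pr$ for all $j$. Then $F^j(u)=0$ for $j\gg0$.
\end{enumerate}
\end{theorem}

\subsection{Preliminaries}
Assumption \ref{H4} is preserved by \'etale base change and by extension of the algebraically closed ground field. So it holds for the Stein factorisation $f:X'\to Y'$ of $X'\to A'$. Note that $\cN$ comes from an ample line bundle on $Y'$.

\begin{lemma}\label{lem:serre}\leavevmode
\begin{enumerate}
\item Let $\mathcal F$ be locally free on $X'$. Then $H^1_E(\mathcal F)$ is finite-dimensional, and $H^1_E(\mathcal F)\to H^1(X',\mathcal F\otimes N_j)$ is bijective for $j\gg0$. Moreover $H^1_E(\cO)=0$.
\item Let $R$ be an effective divisor on $X'$. There is $i\geq1$ such that
\[
H^2(X',N_j)\xrightarrow{F^i}H^2(X',N_{j+i})\to H^2(X',N_{j+i}(R))
\]
is injective for $j\gg0$.
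\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $\mathcal G=\mathcal F^\vee\otimes\Omega^2$. By Serre duality and formal duality, the map in question is dual to
\[
H^1(X',\mathcal G\otimes N_j^{-1})\to H^0(Y',R^1f_*\mathcal G\otimes N_j^{-1}).
\]
This is bijective for $j\gg0$ by Serre vanishing on $Y'$. The sheaf $R^1f_*\mathcal G$ has finite length, and it is zero for $\mathcal F=\cO$ by \ref{H4}.

(2) Let $\tau=f_*\Omega^2$ and let $\mathrm{Tr}$ be the trace of Frobenius. By \ref{H4} we have $\mathrm{Tr}(\tau)=\tau$. Locally on $Y'$, choose a non-zero-divisor $c$ with $c\tau\subset f_*\Omega^2(-R)$. Then $c\tau=\mathrm{Tr}(c^p\tau)\subset\mathrm{Tr}(c\tau)$. So the modules $\mathrm{Tr}^i(c\tau)$ increase to a non-zero stable submodule, which must be $\tau$.

Hence $\mathrm{Tr}^i:F^i_*f_*\Omega^2(-R)\to f_*\Omega^2$ is surjective for some $i\geq1$. After twisting by $N_j^{-1}$ with $j\gg0$, it is surjective on global sections. The assertion is the dual statement.
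\end{proof}

Take $\cV=\cO$, and let $o$ be the composite $\Omega^1[-1]\xrightarrow{\phi}F_*\Omega^\bullet\to F_*\cO$. It is the class of an extension of vector bundles
\[
0\to F_*\cO\to\cQ\xrightarrow{\alpha}\Omega^1\to0.
\]
The map $\phi\circ\alpha$ lifts to a morphism $\cQ[-1]\to F_*\Omega^{\geq1}$. This amounts to a map $\delta:\cQ\to Z^1$ to the sheaf of closed $1$-forms. It satisfies $C\circ\delta=\alpha$, where $C$ is the Cartier operator.

Since $H^1_E(\cO)=0$, the map $\alpha$ identifies $H^1_E(\cQ)$ with a subspace of $H^1_E(\Omega^1)$. Thus $\delta$ defines a $p$-linear operator $\Phi$ on $H^1_E(\Omega^1)$, whose domain is this subspace.

\begin{lemma}\label{lem:purity}
For $j\gg0$, the image of $\Phi^j$ is contained in the span of the classes of the contracted curves.
\end{lemma}

\begin{proof}
The images of the $\Phi^j$ decrease to a subspace $T$. The operator $\Phi$ maps the intersection of $T$ with its domain onto $T$. By dimension, $\Phi$ is defined and bijective on $T$. So $T$ is spanned by fixed vectors.

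Let $\xi=\alpha(t)$ be a fixed vector, and put $z=\delta(t)\in H^1_E(Z^1)$. Then $z$ maps to $\xi$ under both the inclusion and $C$. We have the exact sequence of \'etale sheaves \cite[III.4.14]{Mil}
\[
0\to\mathbb G_m\xrightarrow{p}\mathbb G_m\xrightarrow{d\log}Z^1\xrightarrow{1-C}\Omega^1\to0.
\]
So $z$ comes from $H^1_E(\mathbb G_m/p)$. Restriction from $X'$ to $X'\smallsetminus E$ is surjective on Picard groups and injective on Brauer groups, so $H^2_E(\mathbb G_m)=0$. Therefore $z$ comes from $H^1_E(\mathbb G_m)$, which is the group of divisors supported on $E$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:negative}}
Let us prove (1). Throughout, $j$ is large. The terms of weight $2$ lie in $H^0(\Omega^2\otimes N_j)=0$. Let $S_j\subset H^2(N_j)$ and $T_j\subset H^1(\Omega^1\otimes N_j)$ be the spans of the terms of weight $0$ and $1$ respectively.

The map $D^0(N_j)\to H^2(N_{j+1})$ sends the image of $y_{r,j}$ to $x_{r,j+1}$ if $w_r=0$, and to $0$ otherwise. Since $(g_{rs})$ is invertible, we get
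\[
S_{j+1}=F(S_j)+o(T_j).
\]
By Lemma~\ref{lem:serre}(2), $F$ is injective on $H^2(N_j)$. As $\dim S_j\leq d$, it follows that $S_{j+1}=F(S_j)$ for $j\gg0$.

We claim that $o(T_j)=0$ for $j\gg0$.

\begin{proof}[Proof of the claim]
The inclusion of $X'\smallsetminus E$ is affine, so $\varinjlim_nH^2_E(\cO(nE))=0$. Hence the finite-dimensional image of $o:H^1_E(\Omega^1)\to H^2_E(\cO)$ dies in $H^2_E(\cO(R))$ for some effective divisor $R$. By Lemma~\ref{lem:serre}(1), the space $o(T_j)$ dies in $H^2(N_{j+1}(R))$. But it is contained in $S_{j+1}=F^i(S_{j+1-i})$, which injects into that group by Lemma~\ref{lem:serre}(2).
\end{proof}

Now let $w_r=1$, and write $\sum_sg_{rs}\phi(x_{s,j})=\phi(v)+\phi(\xi)$ with $v\in S_j$ and $\xi\in T_j$. Projecting to $H^2(N_{j+1})$ gives $F(v)=0$, so $v=0$.

By the claim, $\xi=\alpha(t)$ for some $t\in H^1(\cQ\otimes N_j)$. The lift of $\phi(\xi)$ to $\HH^2(\Omega^{\geq1}\otimes N_{j+1})$ is unique, because $H^1(N_{j+1})=0$. Therefore $x_{r,j+1}$ is the image of $\delta(t)$.

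We apply Lemma~\ref{lem:serre}(1) to $\Omega^1$ and to $\cQ$, and view the $T_j$ as subspaces of $H^1_E(\Omega^1)$. We have shown that $\Phi$ is defined on $T_j$ and that $T_{j+1}\subset\Phi(T_j)$. Lemma~\ref{lem:purity} gives (1).

Let us prove (2). By \eqref{eq:higgs}, the class $F^j(u)$ dies in $H^2(\gr^0\cK\otimes\Omega^1\otimes N_j)$ after multiplication by the section $a^*\omega$. By \ref{H2}, this section is non-zero on each component of $X'$. So there are an effective divisor $R$ and a map $\gr^0\cK\otimes\Omega^1\to\cO(R)$ sending it to the canonical section. Hence $F^j(u)$ dies in $H^2(N_j(R))$ for every $j$. We conclude by Lemma~\ref{lem:serre}(2).\qed

\section{Frobenius chains at the generic point}\label{sec:generic}

\begin{theorem}\label{thm:chains}
Let $\kappa\supset k$ be algebraically closed, let $\Lambda\supset\kappa$ be a perfect field, and let $L\in B(\Lambda)$ lie above the generic point of $B_\kappa$. Let $(x_{r,j})$ be a $\cV$-chain for $L$ on $X_\Lambda$, whose type is defined over $\kappa$.
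\begin{enumerate}
\item Let $\cV=\cO$. Assume that the terms of weight $1$ restrict to zero in all the groups $H^1(E_i,\Omega^1_{E_i}\otimes L^{p^j})$. Then the terms of positive weight vanish for $j\gg0$.
\item Let $\cV=\cK$ and $w_1=1$. Let $u\in eH^2(X_\Lambda,L)$ and $0\neq\omega\in\omega_A\otimes\kappa$ be such that $\pr(x_{1,j})=F^j(u)\otimes\omega$ for all $j$. Then $F^j(u)=0$ for $j\gg0$.
\end{enumerate}
\end{theorem}

We extend scalars to $\kappa$, and we put $u=0$ in case (1).

\subsection{Reduction to an isogeny}\label{sec:isog}
By \ref{H3} we have $e\HH^1(\Omega^l[-l]\otimes L^{p^j})=0$ for all $l,j$. So the maps $D^i(L^{p^j})\to D^0(L^{p^j})$ are injective, and a chain is determined by its initial terms $x_{r,0}$.

The initial data $((x_{r,0}),u)$ which extend to a chain satisfying the hypotheses form a vector space, cut out by successive kernels of semilinear maps. Its formation commutes with extension of perfect fields. The conclusions are linear. We may therefore assume that $\Lambda$ is the perfect closure of $\kappa(B)$.

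The initial data are then defined over $\kappa(B')$, for a purely inseparable isogeny $B'\to B$ where $B'$ is a Frobenius twist of $B$. Let $\eta$ be the generic point of $B'$, and let $\cP$ be the pull-back to $X\times B'$ of the Poincar\'e bundle.

Let $\Theta$ be an ample line bundle on $B'$ of degree prime to $p$; it exists by \ref{H2}. The associated isogeny $B'\to\Pic^0(B')$ is \'etale. We pull it back by $X\to A\to\Pic^0(B')$, and obtain a cover $X'\to X$ with a map $a':X'\to B'$. Put $\cN=a'^*\Theta$ and $\mu(x,y)=a'(x)+y$. On $X'\times B'$ we have
\[
\cP\otimes\Theta\simeq\cN^{-1}\otimes\mu^*\Theta.
\]
Using the automorphism $(x,y)\mapsto(x,\mu(x,y))$, we get, for every bounded complex $\mathcal F$ of coherent sheaves on $X'$ and every $n\geq1$,
\begin{equation}\label{eq:kunneth}
\HH^2\bigl(X'\times B',\mathcal F\otimes(\cP\otimes\Theta)^n\bigr)=\HH^2(X',\mathcal F\otimes\cN^{-n})\otimes H^0(B',\Theta^n).
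\end{equation}

Let $\theta_1,\dots,\theta_h$ be a basis of $H^0(B',\Theta)$. We trivialise $\Theta$ at $\eta$. Then each $\mu^*\theta_l$ restricts to a map $\sigma_l:\cN^{-1}\to L$ on $X'_\Lambda$.

\begin{lemma}\label{lem:detect}
Let $\mathcal F$ be a $\Gamma$-equivariant successive extension of the complexes $\Omega^i[-i]$, and let $n$ be a power of $p$.
\begin{enumerate}
\item Let $\pi$ be the projection of $X\times B'$, or of $X'\times B'$, to $B'$. Then $eR^l\pi_*(\mathcal F\otimes\cP^n)$ is zero for $l<2$ and torsion-free for $l=2$.
\item The map
\[
e\HH^2(X',\mathcal F\otimes\cN^{-n})^{\oplus h}\to e\HH^2(X'_\Lambda,\mathcal F\otimes L^n),\qquad(z_l)\mapsto\sum_l\sigma_l^nz_l,
\]
is injective. The same holds for $\mathcal F=F_*(\DR(\cV)/\Fil^i)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The direct image of $\cO_{X'}$ on $X$ is a sum of line bundles in $B$, and the map $B'\to B\xrightarrow{n}B$ is finite. So the codimension bounds of \ref{H3} hold for the perfect complex $eR\pi_*(\mathcal F\otimes\cP^n)$. Assertion (1) follows from Lemma~\ref{lem:depth}.

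By (1), the $e$-part of the left side of \eqref{eq:kunneth} is the space of sections of a torsion-free sheaf on $B'$. It therefore injects into the generic fibre. The $\theta_l^n$ are linearly independent, and this proves the first part of (2).

By the projection formula, the first part of (2) for $pn$ gives the injectivity for $F_*\Omega^i[-i]$. The complex $F_*(\DR(\cV)/\Fil^i)$ is a successive extension of these. Injectivity passes to extensions, because the groups $e\HH^1$ vanish on $X'_\Lambda$ by (1).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:chains}}
The initial data form a rational section of a direct sum of sheaves $eR^2\pi_*(\mathcal F\otimes\cP)$, where $\pi:X\times B'\to B'$. We choose $\Theta$ in \S\ref{sec:isog} so ample that, after multiplication by a non-zero rational function, this section becomes regular when twisted by $\Theta$. By Lemma~\ref{lem:detect}(1), it is then a cohomology class on $X\times B'$. We pull it back to $X'\times B'$ and use \eqref{eq:kunneth}. We obtain
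\[
x_{r,0}=\sum_l\sigma_lx^{(l)}_{r,0},\qquad u=\sum_l\sigma_lu^{(l)},
\]
with $x^{(l)}_{r,0}\in G^{w_r}(\cN^{-1})$ and $u^{(l)}\in eH^2(X',\cN^{-1})$. Pull-back from $X$ to $X'$ is injective on cohomology, since the degree is prime to $p$.

We claim that for each $l$ the $x^{(l)}_{r,0}$ extend to a chain for $\cN^{-1}$ of the same type, in such a way that
\begin{equation}\label{eq:expand}
x_{r,j}=\sum_l\sigma_l^{p^j}x^{(l)}_{r,j}.
\end{equation}

\begin{proof}[Proof of the claim]
Assume that the terms of index $j$ are constructed. Put $z_l=\sum_sg_{rs}\phi(x^{(l)}_{s,j})$. Then $\sum_l\sigma_l^{p^{j+1}}z_l$ is the image of $y_{r,j}$, so it dies in the cohomology of $\DR(\cV)/\Fil^{w_r}$. By Lemma~\ref{lem:detect}(2), so does each $z_l$.

Thus $z_l$ lifts to some $y^{(l)}\in D^{w_r}(\cN^{-p^j})$. Let $x^{(l)}_{r,j+1}$ be its graded image. By uniqueness of lifts over $\Lambda$, we have $y_{r,j}=\sum_l\sigma_l^{p^{j+1}}y^{(l)}$. This gives \eqref{eq:expand} for $j+1$.
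\end{proof}

In case (1), we apply Theorem~\ref{thm:negative}(1) to each of these chains. For $j\gg0$, the $x_{r,j}$ of weight $2$ vanish. Trivialise $L$ near $E$ by a section coming from $A$. Then $\sigma_l$ is constant on each contracted curve, and the cycle class of a curve is killed by its ideal. So by \eqref{eq:expand}, the $x_{r,j}$ of weight $1$ are $\Lambda$-linear combinations of classes of contracted curves of $X'$. They restrict to zero on all these curves. The intersection matrix is a sum of copies of the one in \ref{H1}, so it is invertible, and these terms vanish too.

In case (2), Lemma~\ref{lem:detect}(2) and \eqref{eq:expand} give $\pr(x^{(l)}_{1,j})=F^j(u^{(l)})\otimes\omega$ for all $j$ and $l$. By Theorem~\ref{thm:negative}(2), we have $F^j(u^{(l)})=0$ for $j\gg0$. Hence $F^j(u)=0$.\qed

\section{The action of inertia on cyclic covers}\label{sec:galois}

The main result of this section is Theorem~\ref{thm:local}.

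Let $\chi\in B(\ol K)$ be a torsion point. Let $X_\chi\to X_{\ol K}$ be the pull-back of the cyclic cover of $A_{\ol K}$ defined by $\chi$. Let $\mathsf N(\chi)\subset e\NS(X_\chi)_\Q$ be the subspace of classes which are orthogonal to the curves above the $E_i$, and on which the deck group acts through faithful characters. It is a vector space of dimension at most $b$ over the cyclotomic field $\Q(\chi)$, and it depends only on the group $\langle\chi\rangle$.

We write $\chi=L\cdot\chi_p$, where $L$ has order prime to $p$ and $\chi_p$ has order $p^t$. We identify $L$ with its reduction in $B(k)$. If $t\geq1$, the subgroup of order $p$ of $\langle\chi\rangle$ defines a cyclic cover of $A_{\ol K}$ of degree $p$, and thus a line $\F_p\lambda_\chi\subset V$.

\begin{theorem}\label{thm:local}
There is a closed subset $Z\subsetneq B$ with the following property. If $\mathsf N(\chi)\neq0$ and $L\notin Z$, then $t\geq1$ and $\lambda_\chi$ is fixed by $I$.
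\end{theorem}

\subsection{Classes with small orbit}
Let $L\in B(k)$ have order $n$ prime to $p$. It defines a cyclic \'etale cover $\wt X_W\to X_W$, pulled back from $A_W$, with group $G\simeq\Z/n$. The structure sheaf of its special fibre is $\bigoplus_{i\bmod n}L^i$. Let $\epsilon\in\Z_p[G]$ be the idempotent which cuts out the summands $L^{p^j}$. Then $\F:=\epsilon\F_p[G]$ is a field. For a local system $\mathbb V$ pulled back from $A$, we put
\[
\sH(\mathbb V):=e\epsilon H^2(\wt X_{\ol K},\mathbb V),\qquad\sH:=\sH(\F_p).
\]
Let $\sH_0\subset\sH$ be the $I$-submodule of classes which restrict to zero on all the curves above the $E_i$.

\begin{theorem}\label{thm:orbit}
For every $d$ there is a closed subset $Z_d\subsetneq B$ such that the following holds for $L\notin Z_d$.
\begin{enumerate}
\item If $u\in\sH_0$ and $\#(I\cdot u)\leq d$, then $u$ is fixed by $I$.
\item Let $\wt u\in\sH(\mathbb K)$ be such that $\#(I\cdot\wt u)\leq d$. Assume that its image in $\sH\otimes V$ is $u\otimes\lambda$, where $u\neq0$ is fixed by $I$. Then $\lambda$ is fixed by $I$.
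\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:Faltings} for $\wt X_W$, the module $\sH(\mathbb V)$ corresponds to the object $\bigoplus_jD^0(L^{p^j})$ of $\mathsf{MF}$, where $j$ runs modulo $[\F:\F_p]$. Its graded pieces are the $\bigoplus_jG^i(L^{p^j})$.

An $I$-submodule corresponds to a subobject $M$. Choose a basis $(m_r)$ of $M$ adapted to the filtration, with weights $w_r$ and graded images $\ol m_r$. Write $m_r=\sum_sg_{rs}\phi(\ol m_s)$. The components $x_{r,j}$ of the $\ol m_r$ then form a periodic chain for $L$, and the $y_{r,j}$ are the components of the $m_r$.

\smallskip
\emph{Suppose that (1) fails for $L$.} We apply this construction to the span $\mathsf M$ of $I\cdot u$. We obtain an $\cO$-chain of size at most $d$, whose terms of weight $1$ restrict to zero on the $E_i$. We claim that
\begin{equation}\label{eq:gaps}
\begin{gathered}
\text{among any $d$ consecutive values of $j$,}\\
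\text{one has a non-zero term of positive weight.}
\end{gathered}
\end{equation}

Indeed, $\mathsf M$ is not trivial, so it has a simple subquotient $\mathsf S$ with a positive weight. The $\F[I]$-module $\F\cdot\mathsf M$ has a simple subquotient in which $\mathsf S$ occurs. This subquotient has the form $\mathsf S\otimes_{\F_0}\F$, where $\F_0$ is a common subfield of $\F$ and $\mathrm{End}(\mathsf S)$. Its weights on the summand of index $j$ depend only on $j$ modulo $[\F_0:\F_p]\leq d$, and they are not all zero. By strictness, the graded part of index $j$ of the object attached to $\F\cdot\mathsf M$ is spanned by the $x_{r,j}$. This proves \eqref{eq:gaps}.

\smallskip
\emph{Suppose that (2) fails for $L$.} The line $\F_pu$ corresponds to a $\phi$-fixed vector $u_{dR}$ of weight $0$. Its graded components $u_j\in eH^2(X,L^{p^j})$ satisfy $u_{j+1}=F(u_j)$. By periodicity, none of them is zero.

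The span $V'$ of $I\cdot\lambda$ is not trivial, so its object contains a vector $0\neq\omega\in\omega_A$. The span of $I\cdot\wt u$ maps onto $u\otimes V'$. By strictness, we can choose the basis of its object so that $m_1$ has weight $1$ and maps to $u_{dR}\otimes\omega$. We obtain a $\cK$-chain of size at most $d$ such that
\begin{equation}\label{eq:relation}
\forall j\geq0,\qquad \pr(x_{1,j})=F^j(u_0)\otimes\omega\neq0.
\end{equation}

\smallskip
\emph{Passage to the generic point.} Assume that (1), or (2), fails on a Zariski dense set of $L$. Choose an ultrafilter on this set containing the trace of every non-empty open subset of $B$, and let $\kappa$ be the resulting ultrapower of $k$.

All the groups and maps above are computed by finite complexes of vector bundles on $B$ and by Frobenius. So their formation commutes with ultraproducts. There are finitely many possible sizes and weights. We obtain a point $L_\infty\in B(\kappa)$, generic over $k$, and a chain for $L_\infty$ whose type is defined over $\kappa$. It satisfies either \eqref{eq:gaps} together with the condition on the $E_i$, or \eqref{eq:relation} with $\omega\in\omega_A\otimes\kappa$.

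By shifting the index, we get such a chain for every $L_\infty^{p^j}$, with the same type and the same $\omega$. These points are Zariski dense in $B_\kappa$ by Lemma~\ref{lem:orbit}. A second ultraproduct, indexed by $j$, therefore gives such a chain for a point which is generic over $\kappa$. This contradicts Theorem~\ref{thm:chains}.
\end{proof}

\subsection{Inertia on divisor classes}
Let $I_\infty\leq I$ be the subgroup fixing $K(A[p^\infty])$. The quotient $I/I_\infty$ is a compact $p$-adic Lie group, and the cyclotomic character is trivial on $I_\infty$. The cover $X_\chi$ and its deck transformations are defined over $K(A[p^\infty])$, as a quotient of the pull-back to $\wt X$ of $[p^t]:A\to A$. So $I_\infty$ acts $\Q(\chi)$-linearly on $\mathsf N(\chi)$, through a finite group.

In the rest of this section, \emph{bounded} means bounded independently of $\chi$.

\begin{lemma}\label{lem:tame}
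There is a subgroup $I'\leq I_\infty$ of bounded index whose image in $\mathrm{GL}(\mathsf N(\chi))$ is abelian, is generated by $b$ elements, and has a prime-to-$p$ part of bounded order.
\end{lemma}

\begin{proof}
Jordan's theorem gives $I'$ with the first two properties. The image of $I'$ in the tame quotient of $I$ has bounded index $c$, because $I/I_\infty$ is virtually pro-$p$. We identify the characters of $I'$ of order prime to $p$ with $\Z_{(p)}/\Z$, in such a way that restriction from $I$ is multiplication by $c$.

The cover $X_\chi\to\wt X_{\ol K}$ is Galois of $p$-power degree. So the $I_\infty$-constituents of $H^2(X_\chi,\F_p)$ occur in $H^2(\wt X_{\ol K},\F_p)$. By Theorems~\ref{thm:FL} and~\ref{thm:Faltings}, the reduction $y$ of any character of $I'$ occurring in $\mathsf N(\chi)\otimes_\Q\ol\Q_p$ belongs to $c\,\mathcal C$.

This representation is defined over $\Q$, so all the generators of the group $\langle y\rangle$ belong to $c\,\mathcal C$. The points of exact order $l$ equidistribute in $\mathbb R/\Z$ as $l\to\infty$, and $c\,\mathcal C$ is closed of measure zero. Hence the order of $y$ is bounded.
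\end{proof}

\subsection{Proof of Theorem~\ref{thm:local}}
Assume that $\mathsf N(\chi)\neq0$ and $L\notin\Delta$. Then no $L^{p^j}$ lies in $\Delta$, since $L$ is a power of $L^{p^j}$. By \ref{H3} and Theorem~\ref{thm:Faltings},
\begin{equation}\label{eq:concentrated}
e\epsilon H^l(\wt X_{\ol K},\F_p)=0\qquad\text{for }l\neq2.
\end{equation}

Let $O=\Z_p[\zeta]$, where $\zeta$ has order $p^t$. Let $\varpi=\zeta-1$ if $t\geq1$, and $\varpi=p$ if $t=0$. We view $\chi_p$ as a character $T_pA\to O^\times$, with local system $\mathbb O$. By \eqref{eq:concentrated}, the $O$-module $\sH(\mathbb O)$ is free, and
\[
\sH(\mathbb O)/\varpi^i=\sH(\mathbb O/\varpi^i)\qquad\text{for all }i\geq1.
\]

The space $\sH(\mathbb O)[1/p]$ is a direct summand of $H^2(X_\chi,\Q_p)$. It contains $\epsilon(\mathsf N(\chi)\otimes\Q_p(-1))$, which is non-zero because $\mathsf N(\chi)$ is a non-zero $\Q(\chi)$-vector space. Let $\mathsf W$ be the intersection of this subspace with $\sH(\mathbb O)$, and choose $w\in\mathsf W\smallsetminus\varpi\mathsf W$.

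The image $u$ of $w$ in $\sH$ is non-zero. On the curves above the $E_i$, the local system $\mathbb O$ is trivial and its $H^2$ is torsion-free. So $w$ restricts to zero there, and $u\in\sH_0$.

\subsubsection{The case $t=0$}
The surface $X_\chi=\wt X_{\ol K}$ has good reduction, so $I$ acts trivially on $\NS(X_\chi)_\Q$. Hence $I$ acts on $u$ by the inverse of the cyclotomic character modulo $p$. By Theorem~\ref{thm:orbit}(1), we have $L\in Z_{p-1}$.

\subsubsection{The case $t\geq1$}
We have $O/\varpi^2=\F_p\oplus\F_p\varpi$ and $\chi_p\equiv1+\lambda\varpi\pmod{\varpi^2}$, where $\lambda$ spans $\F_p\lambda_\chi$. A local section of $\mathbb O/\varpi^2$ is a function $c+\varpi h$ on the torsor of division points, with $c$ constant and $h$ affine with linear part $c\lambda$.

The map $c+\varpi h\mapsto h$ is a morphism $\mathbb O/\varpi^2\to\mathbb K$, defined over $K(A[p^\infty])$. Let $\wt u\in\sH(\mathbb K)$ be the image of $w$. Its image in $\sH\otimes V$ is $u\otimes\lambda$.

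We claim that the $I$-orbit of $\wt u$ has bounded cardinality.

\begin{proof}[Proof of the claim]
By \ref{H5}, both $\mathsf W/\varpi^2$ and $\sH(\mathbb K)$ are $\F$-vector spaces of dimension less than $p$. So their automorphisms of $p$-power order have order at most $p$. With Lemma~\ref{lem:tame}, this shows that $I_\infty$ acts on $\mathsf W/\varpi^2$ through a group of bounded order. Thus $\#(I_\infty\cdot\wt u)$ is bounded.

Let $P\leq I$ be the closed normal subgroup generated by the $p$-th powers of the elements of wild inertia. It acts trivially on $\sH(\mathbb K)$. The image of wild inertia in the $p$-adic Lie group $I/I_\infty$ is open, and therefore so is the image of $P$. Hence $I_\infty P$ has finite index in $I$. This index does not depend on $\chi$, and the claim follows.
\end{proof}

The orbit of $u\otimes\lambda$ is then bounded, and so is the orbit of $u$. Let $d$ bound the orbits of $u$ and $\wt u$. If $L\notin Z_d$, then Theorem~\ref{thm:orbit}(1) shows that $u$ is fixed by $I$, and Theorem~\ref{thm:orbit}(2) shows that $\lambda$ is fixed by $I$.

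This proves Theorem~\ref{thm:local}, with $Z=\Delta\cup Z_{p-1}\cup Z_d$.\qed

\section{Proof of the main theorems}\label{sec:proof}

We return to complex varieties. We use Raynaud's theorem \cite{Ray}: in characteristic zero, the Zariski closure of a set of torsion points of an abelian variety is a finite union of torsion cosets.

\subsection{Proof of Theorem~\ref{thm:main} assuming Theorem~\ref{thm:generic}}\label{sec:deduction}
Let $\tau B$ be an irreducible component of the closure of $\Sigma_m(X)$, where $\tau$ is torsion and $B\leq\Pic^0(X)$ is an abelian subvariety. We must show that all the torsion points of $\tau B$ lie in $\Sigma_m(X)$. We may assume that $B\neq0$. Let $a:X\to A$ be the induced morphism to the dual of $B$.

Let $\chi$ be a torsion character, trivial on an abelian cover $X'$, and let $H$ be an ample class on $X$. Consider the $\chi$-eigenspace of the complex vector space with basis the contracted divisors of $X'$. It carries the Hermitian form $D\cdot\ol{D'}\cdot H^{\dim X-2}/\deg(X'/X)$. Let $v(\chi)$ be the rank of this form.

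By the Hodge index theorem, the same form is non-degenerate on $\NS(\chi)$. Therefore $\rho(\chi)\geq v(\chi)$, with equality if $\chi$ is not exceptional.

The eigenspace is an orthogonal sum indexed by the points $y\in A$. The summand of index $y$, with its form, depends only on the restriction of $\C_\chi$ to a neighbourhood of $a^{-1}(y)$. The characters in $B$ are trivial on such a neighbourhood. Hence $v$ is constant on the torsion points of $\tau B$.

We apply Theorem~\ref{thm:generic} to the cyclic cover of $X$ defined by $\tau$. It shows that the exceptional points of $\tau B$ are not dense. So some point of $\Sigma_m(X)\cap\tau B$ is not exceptional, and $v\geq m$. Thus $\rho\geq m$ on all the torsion points of $\tau B$.\qed

\begin{proof}[Proof of the corollaries]
The function $\rho(\chi)$ is bounded by the number of $2$-cells in a cell decomposition of $X$, and
\[
\rho(X_n)=\sum_{m\geq1}\#\{\chi\in\Sigma_m(X)\mid\chi^n=1\}.
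\]
A coset $\tau B$ contains $n^{2\dim B}$ points killed by $n$ if $\tau^n\in B$, and none otherwise. An intersection of torsion cosets is a finite disjoint union of torsion cosets. Inclusion--exclusion gives Corollary~\ref{cor:periodic}.

In Corollary~\ref{cor:simple} no divisor is contracted, and a set of torsion points of $\Pic^0(A)$ which is not dense is finite. So Theorem~\ref{thm:generic} applies.

For Corollary~\ref{cor:jac}, take $X=C_1\times C_2$. Every abelian subvariety of $\Pic^0(X)$ is a product $B_1\times B_2$. If it is non-zero, then either no curve is contracted, or the contracted curves are the fibres of one projection. In both cases $v=0$. So $\Sigma_1(X)$ is finite, and the Picard number of $C_1'\times C_2'$ is bounded.
\end{proof}

It remains to prove Theorem~\ref{thm:generic}. We put $B=\Pic^0(A)$.

\subsection{The case where the image is a curve}
Let $X\to C$ be the Stein factorisation of $a$. Let $X_\eta$ be its generic fibre and $P=\Pic^0(X_\eta)$. Let $C'\to C$ be a connected abelian \'etale cover, and let $Q$ be the quotient of $\NS(X\times_CC')$ by the contracted divisors.

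By Tsen's theorem we have an exact sequence
\[
P(\C(C'))\to Q\to\NS(X_{\ol\eta}).
\]
The group $Q$ is finitely generated, so the divisible group of complex points of the trace maps to zero. By Theorem~\ref{thm:DT}, the rank of $Q$ is bounded. So only finitely many characters of $\pi_1(C)$ are exceptional. The map $B\to\Pic^0(C)$ has finite kernel, and we are done.

\subsection{Some reductions}
From now on $\dim a(X)\geq2$. Then $X$ has finitely many contracted divisors.

\subsubsection{Reduction to surfaces}
Assume that $\dim X\geq3$, and let $S$ be a general hypersurface section of degree $l\geq\dim X$. Containing a given subvariety of positive dimension imposes at least $l+1$ conditions. So $S$ contains no positive-dimensional component of a fibre of $a$. By Bertini's theorem, the contracted divisors of $S$ are then exactly the traces of those of $X$. Also $\dim a(S)\geq2$, and $1$-forms restrict injectively to $S$.

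By the Lefschetz theorem, restriction to $S$ is injective on $\NS(a^*\chi)$. Since $a^*\chi$ is trivial on the fibres of $a$, it is surjective on the parts spanned by contracted divisors. So a character which is exceptional for $X$ is exceptional for $S$.

We may thus assume that $X$ is a surface. The intersection form on the contracted curves is negative definite. If there are $\nu$ of them, then $\chi$ is exceptional if and only if $\rho(a^*\chi)>\nu$.

\subsubsection{Reduction to $\ol\Q$}
We spread out $(X,A,a)$ over a $\ol\Q$-variety, which we shrink so that $\nu$ and the hypotheses are the same on all the fibres. By \cite[Corollary 1.5]{Noot}, there is a $\ol\Q$-point at which specialisation is bijective on $\mathrm{End}(B)$.

Specialisation is bijective on torsion points and does not decrease $\rho$. By Raynaud's theorem, a set of torsion points fails to be dense exactly when it is covered by the kernels of finitely many non-zero endomorphisms. We may therefore assume that everything is defined over $\ol\Q$.

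\subsubsection{Reduction to a Galois cover}
Let $X_1\to X$ be a generically finite surjective morphism of smooth surfaces. Push-forward is surjective on $\NS(a^*\chi)$, and it sends contracted curves to contracted divisors. So a character which is exceptional for $X$ is exceptional for $X_1$.

We replace $X$ by an equivariant resolution of a Galois closure. We may then assume that a finite group $\Gamma$ acts faithfully on $X$ over $A$, that $X/\Gamma\to a(X)$ is birational, and that the contracted curves $E_1,\dots,E_\nu$ are smooth.

\subsection{Verification of the assumptions}\label{sec:spread}
The map $a$ is semismall. By the decomposition theorem \cite{dCM},
\[
Ra_*\C[2]=\mathcal S\oplus\bigoplus_\sigma\sigma\otimes\mathcal M_\sigma.
\]
Here $\sigma$ runs through the irreducible representations of $\Gamma$, and each $\mathcal M_\sigma$ is a simple perverse sheaf. The sheaf $\mathcal S$ has finite support, and its space of sections is the permutation representation on the $E_i$.

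\begin{theorem}[Schnell \cite{Sch}]\label{thm:Schnell}
Let $\mathcal M$ be a simple perverse sheaf of geometric origin on $A$, and let $l\neq0$. The unitary characters $\chi\in B$ with $\HH^l(A,\mathcal M\otimes\C_\chi)\neq0$ form a finite union of torsion cosets of codimension at least $|l|$. If the Euler characteristic of $\mathcal M$ is non-zero, the codimension is at least $|l|+1$.
\end{theorem}

In \cite{Sch} the bounds are stated in the space of all rank one local systems, where codimensions are doubled. The last bound is given there for $l>0$, and the case $l<0$ follows by Verdier duality.

Let $e$ be the sum of the central idempotents of the $\sigma$ for which $\mathcal M_\sigma$ has non-zero Euler characteristic. This set of $\sigma$ is stable under $\mathrm{Aut}(\C)$, so $e\in\Q[\Gamma]$.

For $\chi$ outside a proper closed subset of $B$, the other $\mathcal M_\sigma$ have no cohomology. Then $(1-e)H^2(X,\C_\chi)$ is spanned by contracted curves, by a comparison of dimensions. If such a $\chi$ is exceptional, then $\mathsf N(\chi)\neq0$, where $\mathsf N(\chi)$ is defined over $\ol\Q$ as in \S\ref{sec:galois}. It is therefore enough to prove that
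\[
\Sigma:=\{\chi\in B(\ol\Q)_{\mathrm{tors}}\mid\mathsf N(\chi)\neq0\}
\]
is not Zariski dense.

Let $F_0$ be a number field over which $X$, $a$, the action of $\Gamma$ and the $E_i$ are defined, and over which $A$ is semistable. Then $\Sigma$ is stable under $\Gal(\ol\Q/F_0)$.

We claim that \ref{H1}--\ref{H5} hold for every large prime $p$ and every embedding $\ol\Q\to\ol K$.

\begin{proof}[Proof of the claim]
In characteristic zero, \ref{H3} follows from Theorem~\ref{thm:Schnell} and the Hodge decomposition, and $R^1f_*\Omega^2=0$ by the Grauert--Riemenschneider theorem. These properties, as well as \ref{H1} and \ref{H2}, spread out to almost all places of $F_0$. For the reduction modulo a large prime of a normal surface, the parameter test module equals $f_*\Omega^2$. This is the theorem of Hara \cite[\S5]{Hara}; see also \cite{MS,Smith}. Finally, in \ref{H5} we take for $b$ the number of $2$-cells in a cell decomposition of $X(\C)$.
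\end{proof}

\subsection{End of the proof}
Assume that $\Sigma$ is Zariski dense. By Lemma~\ref{lem:prime}, we can choose a prime $p$ such that the prime-to-$p$ parts of the elements of $\Sigma$ are dense. We take $p$ large enough for \S\ref{sec:spread} and for Lemma~\ref{lem:ramified}.

We partition $\Sigma$ according to the subgroup $\langle\chi\rangle\cap B[p]$. There are finitely many classes, so for one class $\Sigma_0$ the prime-to-$p$ parts are dense. This class is stable under $\Gal(\ol\Q/F_0(B[p]))$.

If its subgroup is trivial, we choose any embedding $\ol\Q\to\ol K$. Otherwise the line $\F_p\lambda_\chi$ is the same for all $\chi\in\Sigma_0$. By Lemma~\ref{lem:ramified}, we can then choose the embedding so that $I$ does not fix $\lambda_\chi$.

In both cases, Theorem~\ref{thm:local} shows that the prime-to-$p$ parts of all the elements of $\Sigma_0$ reduce into a proper closed subset $Z$. This contradicts Lemma~\ref{lem:equi}. Theorem~\ref{thm:generic} is proved.\qed

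\appendix

\section{On perfect complexes}
The following is a form of the acyclicity lemma.

\begin{lemma}\label{lem:depth}
Let $\mathcal F$ be a perfect complex on a smooth variety. Assume that for each $l<2$, the locus where its derived fibre has non-zero $H^l$ has codimension at least $3-l$. Then $\mathcal H^l(\mathcal F)=0$ for $l<2$, and $\mathcal H^2(\mathcal F)$ is torsion-free.
\end{lemma}

\begin{proof}
Let $\mathcal H^{l_0}$ be the lowest non-zero cohomology sheaf, and let $y$ be one of its associated points, of codimension $c$. Then the local cohomology of $\mathcal F$ at $y$ is non-zero in degree $l_0$. At $y$, represent $\mathcal F$ by a minimal free complex, starting in degree $l_1$. Its local cohomology vanishes below degree $l_1+c$, so $l_0\geq l_1+c$.

If $l_1<2$, then $c\geq3-l_1$, and $l_0\geq3$. If $l_1\geq2$, then $l_0\geq2+c$. So $l_0\geq2$, and equality forces $c=0$.
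\end{proof}

\section{On torsion points}

\begin{lemma}\label{lem:orbit}
Let $B$ be an abelian variety over $k=\ol\F_p$, let $\kappa\supset k$ be algebraically closed, and let $x\in B(\kappa)$ be generic over $k$. Then the points $p^jx$ are Zariski dense in $B_\kappa$.
\end{lemma}

\begin{proof}
The closures of the sets $\{p^jx\mid j\geq j_0\}$ decrease to a non-empty closed set $Y$ with $[p]Y=Y$. A power of $[p]$ induces a polarised endomorphism of each component of $Y$. The periodic points of a polarised endomorphism are dense \cite[Theorem 5.1]{Fak}. Here they are torsion points, so they lie in $B(k)$. Hence $Y$ is defined over $k$. It contains a point generic over $k$, so $Y=B_\kappa$.
\end{proof}

In the remaining lemmas, $A$ and $B$ are abelian varieties over a number field $F_0$.

\begin{lemma}\label{lem:prime}
Let $\Sigma$ be a Zariski dense set of torsion points of $B$. For all but finitely many primes $p$, the prime-to-$p$ parts of the elements of $\Sigma$ are Zariski dense.
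\end{lemma}

\begin{proof}
Choose an ultrafilter on $\Sigma$ containing the trace of every non-empty open subset of $B$. For a set $S$ of primes, consider the algebraic subgroups which contain the $S$-primary part of almost every $\chi\in\Sigma$. They are stable under finite intersection. Let $B_S$ be the smallest of their neutral components.

We have $B_{S\cup S'}=B_S+B_{S'}$, and $B_S=B$ when $S$ is the set of all primes. Choose a finite set $S_0$ for which $\dim B_{S_0}$ is maximal among finite sets. Let $p\notin S_0$, and let $S$ be the set of primes other than $p$. Then $B_{\{p\}}\subset B_{S_0}\subset B_S$, so $B_S=B$. Thus the prime-to-$p$ parts are not covered by finitely many proper algebraic subgroups. We conclude by Raynaud's theorem.
\end{proof}

The next lemma is proved by the determinant argument of Faltings \cite{Fal83}.

\begin{lemma}\label{lem:ramified}
Assume that $A$ is semistable. For large $p$, no non-zero element of $H^1(A_{\ol\Q},\F_p)$ is fixed by all the inertia subgroups of $\Gal(\ol\Q/F_0)$ above $p$.
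\end{lemma}

\begin{proof}
Such an element generates a non-zero submodule $V'$ which is unramified above $p$. Inertia at the other finite places acts unipotently. So $\det V'$ is unramified at all finite places, and its order divides the narrow class number $h$ of $F_0$.

Fix a place of good reduction, and take $p$ prime to it. The value of $\det V'$ at its Frobenius is congruent, modulo a prime above $p$, to a non-empty product $\beta$ of Frobenius eigenvalues on $H^1$. So $p$ divides the norm of $\beta^h-1$. There are finitely many $\beta$, and $|\beta|>1$ by Weil's theorem. This leaves finitely many $p$.
\end{proof}

\begin{lemma}\label{lem:equi}
Let $\ol\Q\to\ol K$ induce a place of $F_0$ which is unramified over $p$, and at which $B$ has good reduction. Let $\Sigma$ be a Zariski dense set of torsion points of order prime to $p$, stable under an open subgroup of $\Gal(\ol\Q/F_0)$. Then the reduction of $\Sigma$ is Zariski dense in $B_k$.
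\end{lemma}

\begin{proof}
Otherwise there is a section $z$ of an ample line bundle on the abelian scheme, over the local ring of the place, whose reduction is non-zero and vanishes on the reduction of $\Sigma$. The points of $\Sigma$ lie in $B(W)$, so $\|z\|\leq|p|$ on $\Sigma$ for the model metric. On the other hand, $\|z\|$ is continuous on the Berkovich space, and it equals $1$ at the Gauss point of the abelian scheme.

Choose a sequence in $\Sigma$ which meets every proper closed subset finitely often. By Chambert-Loir's theorem \cite{CL}, its Galois orbits equidistribute towards the Dirac mass at the Gauss point. Integrating $\|z\|$ gives $1\leq|p|$, which is absurd.
\end{proof}

\end{document}
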